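\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb, mathrsfs}
\usepackage{fullpage}
\numberwithin{equation}{section}
\newcommand{\one}{\mathbf{1}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Ver}{\mathrm{Ver}_p}
\newcommand{\Vect}{\mathrm{Vec}}
\newcommand{\sVect}{\mathrm{sVec}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\sL}{\mathsf{L}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ptr}{ptr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

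\begin{document}

\title{The quantum invariants of 3-manifolds modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the invariants of closed 3-manifolds, with values in an algebraically closed field of positive characteristic, that are multiplicative under connected sum and whose gluing matrices have rank at most exponential in the genus. Each is a power of the order of the first homology group times a Reshetikhin--Turaev invariant. As a consequence, Murakami's congruence extends to every quantum invariant and every prime at which that invariant is integral.
\end{abstract}

\maketitle

\section{Introduction}

The constants that appear in the transformation laws of theta functions are Gauss sums. Murakami, Ohtsuki and Okada \cite{moo} turned such sums into invariants of 3-manifolds, and these are now understood as the abelian case of Witten's Chern--Simons theory. The non-abelian invariants were constructed by Reshetikhin and Turaev \cite{rt}, \cite{turaev} from modular categories. Hennings \cite{hennings} and Lyubashenko \cite{lyubashenko} then showed that the category need not be semisimple.

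These invariants have remarkable arithmetic properties. H.~Murakami \cite{murakami} discovered that the $SO(3)$ invariant $\tau_p(M)$ at a root of unity $\zeta$ of prime order $p\geq 5$ is an algebraic integer, and that
\begin{equation}\label{eqn_murakami}
\tau_p(M)\equiv h(M)^{(p-3)/2} \pmod{\zeta-1}
\end{equation}
when $h(M)$ is prime to $p$. Here $h(M)$ is the order of $H_1(M,\mathbb{Z})$ if this group is finite, and $0$ otherwise. A similar collapse is visible in finite gauge theory. If $P\neq 1$ is a Sylow $p$-subgroup of a finite group $G$, then its centralizer is the product of the center of $P$ with a group $G'$ of order prime to $p$, and counting the fixed points of $P$ gives
\begin{equation}\label{eqn_sylow}
|\Hom(\pi_1M,G)|\equiv h(M)^{p-1}\,|\Hom(\pi_1M,G')| \pmod p .
\end{equation}

The present paper shows that \eqref{eqn_murakami} and \eqref{eqn_sylow} are instances of a general law. Our starting point is the work of Gelca and Hamilton \cite{gh}, who characterized the topological quantum field theory (TQFT) of theta functions by a few natural conditions, and who recall the question of whether every TQFT comes from a modular category. We study this question over an algebraically closed field of characteristic $p$, and keep only two consequences of the axioms. The invariant $Z$ should be multiplicative under connected sum, and the matrix of its values on manifolds glued along a surface of genus $g$ should have finite rank, which we require to be at most exponential in $g$. Our main result, Theorem~\ref{thm_main}, says that these conditions hold if and only if
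\[ Z(M)=h(M)^n\,\tau_{\cM}(M), \]
where $0\leq n\leq p-1$ and $\tau_{\cM}$ is the Reshetikhin--Turaev invariant of a ribbon fusion category $\cM$ of \emph{nonzero} dimension which is modular, except possibly for a transparent odd line.

Categories of nonzero dimension lift to characteristic zero. So although characteristic $p$ has many Hopf algebras and finite tensor categories of its own, their Hennings and Lyubashenko invariants are all reductions of familiar ones. In the other direction, let $\tau$ be the invariant of any modular category over $\overline{\mathbb{Q}}$, and let $\mathfrak{p}$ be a prime at which its values are integral. Theorem~\ref{thm_congruence} gives
\[ \tau(M)\equiv h(M)^n\,\tau_{\cD}(M) \pmod{\mathfrak{p}} \]
for all $M$, where $\cD$ has dimension prime to $\mathfrak{p}$. The category $\cD$ plays the part of the group $G'$ in \eqref{eqn_sylow}, although there is no Sylow subgroup from which to construct it.

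The proof explains the factor $h(M)^n$: it is the invariant of an abelian theory. We show that any failure of semisimplicity is caused by a finite commutative group scheme with a nondegenerate quadratic form, and that the Gauss sum of this form splits off from $Z$. The group scheme lives in the Verlinde category $\Ver$ and not necessarily in vector spaces. After it has been removed, we construct $\cM$ from colored tangles, and a rigidity argument eliminates $\Ver$ from the answer.

Gluing matrices underlie the universal construction of \cite{bhmv}; see also \cite{khovanov}. The idea of recognizing partition functions by the exponential growth of their ranks is due to Freedman, Lov\'asz and Schrijver \cite{fls}, for graphs. The TQFTs that are assumed to extend to circles are known to come from modular categories \cite{bdsv}, \cite{lim}. In characteristic zero, the factor $h(M)$ was found in the Hennings invariant of quantum $\mathfrak{sl}_2$ by Chen, Kuppum and Srinivasan \cite{cks}; see \cite{cdgs} for higher rank. Our tools are the Hopf algebra of a handle \cite{cy}, \cite{kerler}, \cite{habiro}, and two theorems on categories of moderate growth, due to Etingof and Penneys \cite{ep} and to Coulembier, Etingof and Ostrik \cite{ceo}. We classify invariants of closed manifolds, and not TQFTs as functors. The growth condition cannot be replaced by finiteness of the ranks, as we show at the end of the paper.

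The plan is as follows. Section~\ref{sec_background} sets up gluing matrices, tangles and the Hopf algebra of a handle. In Section~\ref{sec_abelian} we split off the abelian theory. In Section~\ref{sec_modular} we construct the modular category, prove the main theorem and derive the congruences.

\subsection*{Notation and conventions}

Throughout, $\kk$ is an algebraically closed field of characteristic $p>0$, and $\mathrm{i}\in\kk$ is a square root of $-1$. Closed 3-manifolds are connected and oriented, links and tangles are framed, and $h(M)^0=1$. The braiding of a category is denoted by $c$. An object $X$ is \emph{transparent} if $c_{Y,X}c_{X,Y}=\id$ for all $Y$. For a subobject $A$ of a Hopf algebra, $A^+$ is the kernel of the counit on $A$.

\section{Surgery invariants and tangles}\label{sec_background}

In this section we define the invariants to be classified, state the results that we quote, and attach a Hopf algebra to each invariant.

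\subsection{Multiplicative invariants and gluing matrices}

For a link $L$ in $S^3$ with $m$ components, let $\sL$ be its linking matrix, $\sigma(L)$ its signature and $M_L$ the result of surgery. Let $O$ and $U_\pm$ be the unknots with framings $0$ and $\pm1$.

\begin{definition}
A \emph{multiplicative invariant} with anomaly $a\in\kk^\times$ is a $\kk$-valued invariant $Z$ of closed 3-manifolds with $Z(S^3)=1$ and $Z(M\# M')=Z(M)Z(M')$, together with the link invariant
\[ F(L):=a^{\sigma(L)}Z(M_L). \]
We write $D:=F(O)=Z(S^2\times S^1)$.
\end{definition}

By Kirby's theorem, a link invariant $F$ with $F(\emptyset)=1$ arises in this way exactly when it is multiplicative under split union, is invariant under handle slides, and satisfies $F(U_+)F(U_-)=1$. It is then unchanged when a component is erased together with a $0$-framed meridian.

A \emph{$g$-tangle} is a tangle with $2g$ top points and no bottom points, in which the points $2j-1$ and $2j$ are joined by an arc for each $j$. Closed components are allowed. Two $g$-tangles $T$ and $T'$ give a link $T\cup\overline{T'}$, where $\overline{T'}$ is $T'$ turned upside down.

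\begin{definition}
Let $r_g$ be the rank of the \emph{gluing matrix} $\big(F(T\cup\overline{T'})\big)_{T,T'}$. We say that $Z$ has \emph{moderate growth} if there is a constant $\beta$ such that $r_g\leq\beta^g$ for all $g$.
\end{definition}

\begin{remark}\label{rem_gluing}
The $g$-tangles are the surgery diagrams of connected 3-manifolds bounded by a parameterized surface $\Sigma_g$ of genus $g$, and $T\cup\overline{T'}$ presents the manifold obtained by gluing two of them \cite{turaev}, \cite{gh}. By Wall's formula \cite{wall}, the factor $a^{\sigma}$ accounts for the Maslov index in the gluing rule. So if $Z$ comes from a TQFT $\mathscr{V}$ with anomaly $a$, then $r_g\leq\dim\mathscr{V}(\Sigma_g)$.
\end{remark}

\begin{definition}
A ribbon fusion category $\cM$ of nonzero global dimension is \emph{modular up to parity} if its transparent objects form either $\Vect$ or, in characteristic different from $2$, the category $\sVect$ whose odd line $\Pi$ has twist $1$ and dimension $-1$.
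\end{definition}

The first case is that of a modular category; the second is studied in \cite{lacabanne}. Let $X_i$ represent the simple objects up to tensoring by $\Pi$, let $d_i$ be their dimensions, and choose $D$ with $D^2=\sum d_i^2$. Coloring every component of a link by $\sum (d_i/D)X_i$ defines, by the usual argument \cite{turaev}, \cite{bruguieres}, a multiplicative invariant $\tau_{\cM}$.

\begin{proposition}\label{prop_converse}
The invariants $h^n\tau_{\cM}$ have moderate growth.
\end{proposition}

\begin{proof}
The gluing matrix of $\tau_{\cM}$ factors through $\Hom(\one,(\bigoplus X_i\otimes X_i^*)^{\otimes g})$. For $h$, we have
\begin{equation}\label{eqn_det}
\mathrm{i}^{-\sigma(L)}h(M_L)=\mathrm{i}^{-m}\det\sL .
\end{equation}
The linking matrix of $T\cup\overline{T'}$ is the sum of two matrices that overlap in a $g\times g$ block, so Laplace expansion gives $r_g\leq 4^g$. Finally, the rank of an entrywise product of matrices is at most the product of their ranks.
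\end{proof}

The Hennings and Lyubashenko invariants have moderate growth for the same reason as $\tau_{\cM}$, with the end of the category in place of $\bigoplus X_i\otimes X_i^*$.

\subsection{Tensor categories of moderate growth}

Our categories are $\kk$-linear, closed under direct sums and summands, and satisfy $\End(\one)=\kk$. Such a category has moderate growth if $\dim\End(X^{\otimes n})$ is at most exponential in $n$ for each $X$. A morphism $f$ is \emph{negligible} if $f'f$ has trace zero for all $f'$.

\begin{theorem}[Etingof--Penneys \cite{ep}]\label{thm_ep}
In a ribbon category of moderate growth, every nilpotent endomorphism has trace zero.
\end{theorem}

In particular the radical of each endomorphism algebra is negligible, so such a category is semisimple if it has no nonzero negligible morphisms.

Recall that $\Ver$ is the quotient of the category of tilting modules for $SL_2(\kk)$ by the negligible morphisms \cite{ostrik}. It is a symmetric fusion category whose simple objects $L_1=\one,L_2,\ldots,L_{p-1}$ are the images of the simple modules of dimensions $1,\ldots,p-1$. We have $\mathrm{Ver}_2=\Vect$, and for odd $p$ the invertible objects $L_1$ and $L_{p-1}=\Pi$ span $\sVect$.

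\begin{theorem}[Coulembier--Etingof--Ostrik \cite{ceo}]\label{thm_ceo}
Every semisimple rigid symmetric category of moderate growth admits a symmetric tensor functor to $\Ver$.
\end{theorem}

In a commutative algebra in $\Ver$, the simple summands other than $\one$ generate a nilpotent ideal \cite{venkatesh}. Such an algebra is therefore a product of local algebras, each with nilpotent maximal ideal and residue algebra $\one$. It is \emph{reduced} if it is a product of copies of $\one$. In a commutative Hopf algebra, the translations by $\kk$-points permute the local factors transitively.

We also use the following form of the modularization of \cite{bruguieres}. Let $\cE$ be a full semisimple tensor subcategory of a ribbon category $\cN$, consisting of transparent objects with trivial twist, and let $\Phi:\cE\to\Ver$ be a symmetric tensor functor. The sum $\bigoplus_E E^*\boxtimes\Phi(E)$ over the simple objects of $\cE$ is a commutative algebra in the ind-completion of $\cN\boxtimes\Ver$. The summands of its finitely generated free modules form a ribbon category $\cN_\Phi$. It receives a faithful ribbon functor from $\cN$, it contains $\Ver$ as a full subcategory of transparent objects, and in it each $E\in\cE$ is identified with $\Phi(E)$. If $X$ belongs to a full semisimple subcategory containing $\cE$, and $X_0$ is the sum of its simple summands that lie in $\cE$, then
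\begin{equation}\label{eqn_basechange}
\Hom_{\cN_\Phi}(T,X)=\Hom_{\Ver}(T,\Phi(X_0)),\qquad T\in\Ver .
\end{equation}

\subsection{The Hopf algebra of a handle}

Fix a multiplicative invariant of moderate growth. Take the category whose morphisms are linear combinations of unoriented tangles, and divide by those $f$ for which $F$ vanishes on the closure of $f'f$ for all $f'$. Completing under sums and summands gives a ribbon category $\cT$ without negligible morphisms. It is generated by a self-dual object $R$, the point, and a link $L$ is the scalar $F(L)$ in it. In $\cT$ a strand may be slid over a closed component, and a closed component may be erased along with a $0$-framed meridian.

Let $\kappa\in\End(R\otimes R)$ consist of a cap joining the bottom points, a cup joining the top points, and a $0$-framed circle that encircles the cap and the cup together. Then
\begin{equation}\label{eqn_kappa}
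\kappa\circ T=T\quad\text{if the two points to which $\kappa$ is applied are joined by an arc of $T$.}
\end{equation}
Indeed, the cap closes up the arc. Slide the cup over the resulting component, and erase this component with the circle, which has become its meridian. In particular $\kappa$ is idempotent. We denote its image by $H$. By \eqref{eqn_kappa}, the space $\Hom(\one,H^{\otimes g})$ is spanned by the $g$-tangles and has dimension $r_g$.

An operation on arcs may be applied to the cup of $\kappa$, and so defines a morphism out of $H$. The slide used for \eqref{eqn_kappa} shows that this morphism performs the same operation on any arc. In this way we obtain the following structure, which is that of the punctured torus in the cobordism category; see \cite{cy}, \cite{kerler}, \cite{habiro}, \cite{bbdp}.

\begin{proposition}\label{prop_hopf}
\leavevmode
\begin{enumerate}
\item $H$ is a Hopf algebra in $\cT$. The unit $\eta$ is the trivial arc, the product $\mu$ joins two arcs, the counit $\varepsilon$ erases an arc, the coproduct $\Delta$ doubles it, and the invertible antipode $S$ reverses it.
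\item Coloring the arc by $X\in\cT$ gives a morphism $H\to X\otimes X^*$, and thus an action of $H$ on $X$. These \emph{canonical} actions commute with all morphisms and are compatible with tensor products and duals. The canonical action on $R$ is faithful, and that on $H$ is the adjoint action $\ad=\mu(\mu\otimes S)(\id\otimes c)(\Delta\otimes\id)$.
\item Closing the arc is a two-sided cointegral $\lambda:H\to\one$. The trivial arc with a $0$-framed meridian is a two-sided integral $\Lambda:\one\to H$, which acts on $X$ by encircling it. We have $\lambda\Lambda=1$ and $\varepsilon\Lambda=\lambda\eta=D$, and the pairing $\lambda\mu$ is nondegenerate.
\item The arc $v$ with framing $1$ acts as the twist, and $S(v)=v$. The clasp $\gamma:\one\to H\otimes H$ defined by $\Delta(v)=(v\otimes v)\gamma$ acts as the double braiding. It is a nondegenerate Hopf copairing; we write $\omega:H\otimes H\to\one$ for the inverse pairing.
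\end{enumerate}
\end{proposition}

The properties of $\lambda$ and $\Lambda$ express the two moves allowed in $\cT$, and the other identities are isotopies of arcs. The pairing $\lambda\mu$ is the restriction to $H$ of the self-duality of $R\otimes R$. The clasp is nondegenerate because contracting two clasps by $\lambda\mu$ gives $\kappa$, up to reversal of an arc. That $\omega$ is a Hopf pairing means that the product in either variable is transposed to the coproduct in the other; the order of the factors will never matter. We use Sweedler's notation when the crossings are determined by the context. We shall need the identity
\begin{equation}\label{eqn_commute}
\mu=\mu(\ad\otimes\id)(\id\otimes c)(\Delta\otimes\id),
\end{equation}
which holds in every braided Hopf algebra.

Let $\cC\subset\cT$ be the full subcategory generated by $H$ under tensor products, sums and summands. It has moderate growth, so it is semisimple by Theorem~\ref{thm_ep}. Let $\cE\subset\cC$ consist of the objects whose canonical action is trivial. By Proposition~\ref{prop_hopf}(4), they are transparent in $\cT$ and have trivial twist. Using Theorem~\ref{thm_ceo}, we fix $\Phi:\cE\to\Ver$, and we call a commutative algebra in $\cE$ local or reduced if its image under $\Phi$ is.

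For $X\in\cC$, the summand $X_0$ is the object of invariants of $X$, because every subobject of $X$ is a submodule. By \eqref{eqn_commute}, $H_0$ is a central subalgebra of $H$.

\subsection{Colors}

A \emph{color} is a morphism $\varphi:H\to\one$. Every oriented link $L$ is the closure of an $m$-tangle $T$ without closed components, and we set
\[ F(L;\varphi_1,\ldots,\varphi_m):=(\varphi_1\otimes\cdots\otimes\varphi_m)\circ T . \]
This does not depend on $T$. Indeed, $\varphi_j=\lambda(z_j\,\cdot\,)$ for a unique $z_j:\one\to H$, so the right-hand side is the link $L$ with the action of $z_j$ inserted as a coupon on the $j$th component. We write $F(L;\varphi)$ when all colors are equal, so that $F(L)=F(L;\lambda)$. A component colored by the convolution $\varphi*\psi=(\varphi\otimes\psi)\Delta$ is the same as two parallel components colored by $\varphi$ and $\psi$. All of this applies also in $\cT_\Phi$, and to colors with values in an invertible object of $\cE$.

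\section{The splitting of the abelian theory}\label{sec_abelian}

The aim of this section is to show that $F$ is divisible by $\det\sL$ whenever $D=0$.

\subsection{The Hopf center}

Let $K$ be the largest subcoalgebra of $H$ that is contained in $H_0$. By maximality it is a Hopf subalgebra, and it is commutative. It is also cocommutative. Indeed, $c_{R,R}$ commutes with the action of $K$ on $R\otimes R$; but since $K$ is transparent, conjugating this action by $c_{R,R}$ exchanges the two factors of the coproduct, and $R$ is faithful.

Let $I\subset H$ be the largest subobject that acts by zero on all objects of $\cC$. It is a Hopf ideal, since $\cC$ is closed under tensor products and duals. Let $\pi:H\to\bar H:=H/I$ be the projection.

\begin{proposition}\label{prop_center}
\leavevmode
\begin{enumerate}
\item $\bar H$ has a two-sided integral $\bar\Lambda:\one\to\bar H$ with $\varepsilon\bar\Lambda=1$.
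\item $I\subset K^+H$.
\item There is an idempotent $e:\one\to H$ with $\varepsilon(e)=1$ such that $B:=eH$ is a local quotient algebra of $K$. If $D=0$, then $B\neq\one$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{bklt}, a Hopf algebra in a rigid braided category with split idempotents has left and right integrals and cointegrals, based on an invertible object and unique up to scalars, and an integral pairs invertibly with a cointegral. Let $\bar\Lambda$ be a left integral of $\bar H$. Its action on $X\in\cC$ has invariant image, and hence vanishes on the simple objects outside $\cE$. On $\cE$ it acts through $\varepsilon\bar\Lambda$. As $\bar H$ acts faithfully on $\cC$, we get $\varepsilon\bar\Lambda\neq0$. So the invertible object is $\one$, and after scaling, $\bar\Lambda$ acts on each $X$ as the projection onto $X_0$. By faithfulness it is two-sided. This proves (1).

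The local factor of $\Phi(H_0)$ on which $\varepsilon$ is nonzero is the annihilator of a high power of $\Phi(H_0^+)$, and that power is the complementary factor. The decomposition therefore comes from $\cE$. Let $e$ be the unit of the corresponding factor of $H_0$, so that $eH_0^+$ is nilpotent. Since $\cC$ is semisimple, the idempotent $\pi(e)-\bar\Lambda$ lifts to $\Hom(\one,eH_0^+)$. Thus $\pi(e)=\bar\Lambda$.

Let $\bar\lambda:\bar H\to\one$ satisfy $(\bar\lambda\otimes\id)\Delta=\eta\bar\lambda$ and $\bar\lambda\bar\Lambda=1$. Put $\theta:=(\bar\lambda\pi\otimes\id)\Delta:H\to H$, and let $Y$ be its image. We claim that $Y\subset K$. On $Y$ we have $(\pi\otimes\id)\Delta=\eta\otimes\id$. The adjoint action factors through $\pi$, so \eqref{eqn_commute} gives $\mu=\mu c$ on $Y\otimes H$. Applying $S\mu=\mu c(S\otimes S)$ turns this into $\mu=\mu c$ on $H\otimes S(Y)$. Hence
\[ \ad(x\otimes y)=x_{(1)}S(x_{(2)})\,y=\varepsilon(x)y\quad\text{on }H\otimes S(Y), \]
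and $Y\cong S(Y)$ belongs to $\cE$. Moreover $\Delta(Y)\subset Y\otimes H$. The coefficients of this comodule form a subcoalgebra that contains $Y$ and is a quotient of $Y^*\otimes Y$. It lies in $H_0$, which proves the claim.

Using the antipode axiom, we compute
\[ \theta(xe_{(1)})\,S(e_{(2)})=\bar\lambda\pi(x_{(1)}e)\,x_{(2)}=\bar\lambda\big(\pi(x_{(1)})\bar\Lambda\big)\,x_{(2)}=x . \]
Since $\varepsilon\theta=\bar\lambda\pi$ vanishes on the ideal $I$, we have $\theta(I)\subset K^+$, and (2) follows.

Finally $\pi(B)=\bar\Lambda\bar H\cong\one$, so $B=eK+eI=eK+(eK^+)B$. As $eK^+$ is nilpotent, $B=eK$. If $D=0$, then $\Lambda=e\Lambda$ is a nonzero morphism $\one\to B^+$.
\end{proof}

\subsection{A self-dual group scheme}

From now until the end of the section we assume that $D=0$. Then $K$ is not reduced, by Proposition~\ref{prop_center}(3).

Let $A$ be any commutative and cocommutative Hopf algebra in $\cE$. The convolution powers $[n]$ of its identity map are Hopf endomorphisms, and $[n]$ acts on $A^+/(A^+)^2$ as multiplication by $n$. Translating to the other points, we see that the radical $\mathfrak{n}$ of $\Phi(A)$ satisfies
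\begin{equation}\label{eqn_radical}
[p]\,\mathfrak{n}\subset\mathfrak{n}^2 .
\end{equation}
The group of $\kk$-points is finite, so it follows that $[N]=\eta\varepsilon$ for some $N\geq1$.

Apply this to $K$, and write $N=qN'$, where $q$ is a power of $p$ and $N'$ is prime to $p$. The Chinese remainder theorem gives $K=A\otimes A'$, with $A$ killed by $q$ and $A'$ killed by $N'$. The factor $A'$ is reduced, because $N'$ annihilates its cotangent space. Hence $A$ is not reduced.

\begin{proposition}\label{prop_selfdual}
The pairing $\omega$ is nondegenerate on $A$. Consequently there is a retraction of Hopf algebras $\rho:H\to A$ such that $(\rho\otimes\id)\gamma$ factors through $A\otimes A$.
\end{proposition}

\begin{proof}
Let $\rho':H\to A^*$ be the surjection of Hopf algebras $x\mapsto\omega(\,\cdot\,,x)$, and consider the Hopf algebra $C:=A^*/\rho'(A^+)A^*$. We first show that $C=\one$.

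The map $\rho'$ is trivial on $A'$, since $q$ and $N'$ are coprime. So $H\to C$ kills $K^+H$, and by Proposition~\ref{prop_center}(2) it factors through $\bar H$. The image of $\bar\Lambda$ is an integral of $C$ with counit $1$. Therefore $C$ is reduced, and $\Phi(C)$ is the algebra of functions on a finite $p$-group. Its dual is the group algebra of a $p$-group, which is local. Thus $U:=C^*$ is a Hopf subalgebra of $A$ such that $U^+$ is nilpotent and $\omega=\varepsilon\otimes\varepsilon$ on $U\otimes K$.

Under $\omega$, the quotient algebra $B$ of $H$ is dual to a subcoalgebra of $H$. This subcoalgebra is isomorphic to $B^*\in\cE$, so it lies in $K$. It follows that $U^+$ maps to zero in $B$.

We now consider arbitrary $H$-modules in $\cC$, with $H$ acting on itself by left multiplication. Both $B$ and $M:=H/U^+H$ are killed by $U^+$, and hence so is $B\otimes M$. The module $H\otimes M$ is free, by the usual isomorphism built from $\Delta$ and $S$. Since $\cC$ is semisimple, its summand $B\otimes M$ is projective. The surjection $\varepsilon\otimes\id:B\otimes M\to M$ therefore lifts to a map $B\otimes M\to H$, which is onto because $U^+H$ is nilpotent. So $U^+$ kills $H$. Thus $U=\one$ and $C=\one$.

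By translation, each fiber of $\Phi(A^*)$ over a point of $\Phi(A)$ is now $0$ or $\one$. As the radical of $\Phi(A)$ is nilpotent, $\rho'|_A$ is surjective, and hence bijective. Set $\rho:=(\rho'|_A)^{-1}\rho'$. The last assertion holds because $\gamma$ is inverse to $\omega$.
\end{proof}

\subsection{The Gauss sum}

Let $t$ be the integral of $A$, and let $\lambda_A$ be its cointegral, normalized by $\lambda_AS(t)=1$. For the moment they are based on some invertible object of $\cE$. Consider the colors
\[ \varphi:=\lambda_A\rho,\qquad \psi:=\lambda(t\,\cdot\,). \]

\begin{proposition}\label{prop_factor}
The morphisms $t$ and $\lambda_A$ are based on $\one$, and $F(L)=F(L;\varphi)\,F(L;\psi)$ for every oriented link $L$.
\end{proposition}

\begin{proof}
The cointegral property of $\lambda$ gives $x_{(1)}\lambda(tx_{(2)})=S(t_{(1)})\lambda(t_{(2)}x)$. Applying $\varphi$, we find
\[ (\varphi*\psi)(x)=\lambda_AS(t_{(1)})\,\lambda(t_{(2)}x)=\lambda(x). \]
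So $F(L)$ is the value of two parallel copies of $L$, colored by $\varphi$ and $\psi$.

Consider a crossing between the two copies. The part of the link outside a small ball around it gives a morphism $T:\one\to H\otimes H$, and the two choices of crossing have the values $(\varphi\otimes\psi)(T)$ and $(\varphi\otimes\psi)(T\gamma)$. These are equal: the second leg of $(\rho\otimes\id)\gamma$ lies in $A$, where multiplication by $t$ replaces it by its counit, and $(\id\otimes\varepsilon)\gamma=\eta$. We may therefore pull the two copies apart, which gives the formula. For $L=U_+$ the formula shows that $\varphi(v)$ is a nonzero morphism from $\one$ to the invertible object in question.
\end{proof}

\begin{proposition}\label{prop_gauss}
There are $\nu\in\kk^\times$ and $1\leq n\leq p-1$ such that $F(L;\varphi)=\nu^m(\det\sL)^n$ for all $L$.
\end{proposition}

\begin{proof}
Put $u:=\rho(v)$ and $b:=(\rho\otimes\rho)\gamma$. Then $b$ is a symmetric bicharacter, $\Delta(u)=(u\otimes u)b$, and $S(u)=u$. Applying $\mu(S\otimes\id)$ gives $\mu(b)=u^2$. By \cite[\S3]{habiro}, an $m$-tangle without closed components is built from trivial arcs, curls and clasps by juxtaposing, braiding and joining arcs. Since $A$ is commutative and transparent, it follows that $F(L;\varphi)$ is the Gauss sum
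\begin{equation}\label{eqn_gauss}
G(\sL):=\lambda_A^{\otimes m}\Big(\prod_j u_j^{\sL_{jj}}\prod_{j<k}b_{jk}^{\sL_{jk}}\Big),
\end{equation}
where the subscripts indicate tensor factors.

The function $G$ is multiplicative under direct sums, and $\nu:=G(\langle1\rangle)$ is nonzero by Proposition~\ref{prop_factor}. It is invariant under change of basis by $SL_m(\mathbb{Z})$, because elementary matrices preserve $\lambda_A^{\otimes m}$. We have $b^q=1$, so $u^q$ is grouplike and $u^{q^2}=1$. Thus $G(\sL)$ depends only on $\sL$ modulo $q^2$, and it is invariant under $SL_m(\mathbb{Z}/q^2)$.

We claim that $\lambda_A$ vanishes on the subalgebra $A_1:=[p]A$. As $A$ is self-dual, this amounts to $[p]t=0$. Let $\ell$ be maximal with $\mathfrak{n}^\ell\neq0$. Then $\ell\geq1$ since $A$ is not reduced. The part of $\mathfrak{n}^\ell$ in the local factor at the identity is nonzero and is killed by $A^+$, so it is the image of $t$. By \eqref{eqn_radical}, $[p]t$ lies in $\mathfrak{n}^{2\ell}=0$, as claimed.

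Suppose that $p$ divides $\det\sL$. Choose a primitive integer vector $x$ with $\sL x\equiv0$ modulo $p$, and take $(x,x)$ as the first vector of a basis for $\sL\oplus\sL$. In this basis the first row is divisible by $p$, and its diagonal entry by $2p$. Now
\[ b^p=([p]\otimes\id)b=(\id\otimes[p])b \]
lies in $A_1\otimes A_1$, and so $u^{2p}=\mu(b^p)$ lies in $A_1$. Hence the first leg of the product in \eqref{eqn_gauss} lies in $A_1$, and $G(\sL)^2=G(\sL\oplus\sL)=0$.

Suppose next that $\det\sL$ is prime to $p$. If $p$ is odd, then $\sL$ is equivalent under $SL_m(\mathbb{Z}/q^2)$ to $\langle1,\ldots,1,\det\sL\rangle$. So $G(\sL)=\nu^m\chi(\det\sL)$, where $\chi(w):=G(\langle w\rangle)/\nu$ is a character of $(\mathbb{Z}/q^2)^\times$. As $\kk^\times$ has no $p$-torsion, $\chi(w)=w^n$ for some $1\leq n\leq p-1$.

If $p=2$, then $\sL\oplus\langle1\rangle$ is diagonalizable under $SL_{m+1}(\mathbb{Z}/q^2)$, and it suffices to show that $G(\langle w\rangle)=\nu$ for odd $w>0$. Multiplication by an integral quaternion of norm $w$ carries $\langle1\rangle^{\oplus4}$ to $\langle w\rangle^{\oplus4}$ and has determinant $w^2$. The sum of $q^2$ copies of this map has determinant $1$ modulo $q^2$. So $G(\langle w\rangle)^{4q^2}=\nu^{4q^2}$, and in characteristic $2$ this gives $G(\langle w\rangle)=\nu$. We take $n=1$.
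\end{proof}

\begin{theorem}\label{thm_split}
If $D=0$, then $Z=h^nZ_1$, where $1\leq n\leq p-1$ and $Z_1$ is a multiplicative invariant of moderate growth with a strictly smaller rank $r_1$.
\end{theorem}

\begin{proof}
Set $F_1(L):=(\nu\,\mathrm{i}^n)^mF(L;\psi)$. By Propositions~\ref{prop_factor} and~\ref{prop_gauss},
\[ F(L)=(\mathrm{i}^{-m}\det\sL)^n\,F_1(L). \]
In particular $F_1(U_+)F_1(U_-)=1$, and $F_1$ is clearly multiplicative. The integral $S(t)$ is a multiple of $t$, and reversing the orientation of $U_+$ shows that $S(t)=t$. So $F_1$ does not depend on orientations. When one component slides over another, the coupon $t$ of the second acts on the two parallel strands by $\Delta(t)$. Since $(t\otimes\eta)\Delta(t)=t\otimes t$, the function $F_1$ is invariant under handle slides. It therefore defines a multiplicative invariant $Z_1$, and $Z=h^nZ_1$ by \eqref{eqn_det}.

A $g$-tangle with the coupon $t$ on each closed component is an element of $\Hom(\one,H^{\otimes g})$. Up to rescaling rows and columns, the gluing matrix of $F_1$ is obtained by pairing two such elements, after multiplying one of them by $t^{\otimes g}$. Its rank is thus at most $r_g$. For $g=1$ it is less than $r_1$, because $t$ is nilpotent.
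\end{proof}

\section{The modular category associated to an invariant}\label{sec_modular}

\subsection{The simple colors}

In this subsection and the next we assume that $D\neq0$. The action of $\Lambda/D$ on $X\in\cC$ then has invariant image and is the identity on $X_0$, so it is the projection onto $X_0$.

\begin{proposition}\label{prop_reduced}
The algebra $H_0$ is reduced, and $\dim\Hom_{\cT_\Phi}(\one,H^{\otimes g})\leq\beta^{2g}$.
\end{proposition}

\begin{proof}
By \eqref{eqn_basechange}, the dimension in question is the multiplicity $s$ of $\one$ in $\Phi(Y)$, where $Y=(H^{\otimes g})_0$. The action of the symmetric group $S_{sN}$ on $(\kk^s)^{\otimes sN}$ factors through its image in $\End(Y^{\otimes sN})$, and some basis vector has an orbit of size $(sN)!/(N!)^s$. Hence
\[ (sN)!/(N!)^s\leq r_{2gsN}\leq\beta^{2gsN}. \]
Letting $N\to\infty$ gives $s\leq\beta^{2g}$.

So Theorem~\ref{thm_ep} applies to the subcategory of $\cT_\Phi$ generated by $H$. For $z:\one\to\Phi(H_0)$, the trace of multiplication by $z$ on $H$ is $D\lambda(z)$, because the closure of $\kappa$ is a trivial link with two components. Hence $\lambda(z)=0$ when $z$ is nilpotent. Also $\lambda$ vanishes on the simple summands of $\Phi(H_0)$ other than $\one$. Thus it vanishes on the radical. But the radical is an ideal and $\lambda\mu$ is nondegenerate on $H_0$, so the radical is zero.
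\end{proof}

We now work in $\cT_\Phi$. There $H_0$ is a sum of copies of $\one$, with a basis of orthogonal idempotents $e_i$, and $\lambda(e_i)\neq0$. Choose $s_i\in\kk$ with $s_i^2=\lambda(e_i)/D$, and define the \emph{simple colors}
\[ \varphi_i:=s_i^{-1}\lambda(e_i\,\cdot\,),\qquad\text{so that}\qquad \lambda=\sum_i s_i\varphi_i . \]
The unknot colored by $\varphi_i$ has the value $d_i:=Ds_i$, and $\sum d_i^2=D^2$. The action of $\Lambda$ on $H$ is $D$ times the projection onto $H_0$, that is,
\begin{equation}\label{eqn_projection}
\ad(\Lambda\otimes\id)=\sum_i s_i^{-2}\;e_i\circ\lambda(e_i\,\cdot\,).
\end{equation}

The simple colors give an invariant of colored oriented links that is multiplicative under split union. Let $\cN$ be the ribbon category obtained from it in the way that $\cT$ was obtained from $F$, and let $X_i\in\cN$ be the point of color $\varphi_i$. An uncolored closed component stands for the color $\lambda$, and strands may still be slid over it. For $Y\in\cN$, let $P_Y$ be $D^{-1}$ times the endomorphism that encircles $Y$ by an uncolored $0$-framed circle.

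\begin{proposition}\label{prop_reconnect}
In $\cN$ we have $P_{X_i\otimes X_j^*}=0$ for $i\neq j$, and
\begin{equation}\label{eqn_reconnect}
P_{X_i\otimes X_i^*}=d_i^{-1}\;\mathrm{cup}\circ\mathrm{cap}.
\end{equation}
Moreover, $\cN$ has moderate growth and is semisimple.
\end{proposition}

\begin{proof}
We must compare the encircled pair of strands with $\delta_{ij}s_i^{-1}\,\mathrm{cup}\circ\mathrm{cap}$, after closing both by an arbitrary outer tangle. The orientations allow the outer arcs to join the four endpoints in two ways.

Suppose that they join the two left endpoints and the two right endpoints. Read from left to right, the encircled pair is $\kappa$, while $\mathrm{cup}\circ\mathrm{cap}$ is the identity. By \eqref{eqn_kappa} we may remove $\kappa$. This merges two components into one, which carries the coupon $e_ie_j$ and the factor $s_i^{-1}s_j^{-1}$. The other side gives the same result.

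Suppose that they join the two top endpoints and the two bottom endpoints. Then $i=j$, and by \eqref{eqn_kappa} we may restrict both tangles to $H$. The first closure has one component through the four points, so it contributes $s_i^{-1}e_i\cdot\ad(\Lambda\otimes\id)$. The second has two, so it contributes $s_i^{-3}e_i\circ\lambda(e_i\,\cdot\,)$. These agree by \eqref{eqn_projection}.

Now consider the colored tangles with $2g$ given top points and no bottom points. Two arcs of the same color can be brought together so as to form $\mathrm{cup}\circ\mathrm{cap}$, and \eqref{eqn_reconnect} then exchanges their endpoints. So the space of such tangles in $\cN$ is spanned by those that match the endpoints in one fixed way. After braiding the endpoints, these are $g$-tangles with colored closed components. The value of any given closure of such a tangle is a linear function of its class in $\Hom_{\cT_\Phi}(\one,H^{\otimes g})$. The space therefore has dimension at most $\beta^{2g}$, and Theorem~\ref{thm_ep} applies.
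\end{proof}

\subsection{The fusion category}

\begin{theorem}\label{thm_fusion}
If $D\neq0$, then $Z=\tau_{\cM}$ for a category $\cM$ that is modular up to parity.
\end{theorem}

\begin{proof}
The proof has two parts. We first construct a fusion category whose transparent objects form $\Ver$, and then we cut it down.

\subsubsection*{Construction over $\Ver$}

Let $\cN'$ be the subcategory of transparent objects of $\cN$. A strand that passes over the image of $P_Y$ can be made to pass under it by a slide over the circle, and $P_Y$ is the identity when $Y$ is transparent. So $P_Y$ is the projection onto the transparent part of $Y$. Sliding a transparent object over an uncolored $U_+$ and then unlinking it shows that its twist is trivial. Choose $\Phi':\cN'\to\Ver$ by Theorem~\ref{thm_ceo}, and put $\widetilde{\cM}:=\cN_{\Phi'}$.

By Proposition~\ref{prop_reconnect}, the transparent part of $X_i\otimes X_j^*$ is $\one$ if $i=j$, and $0$ otherwise. Hence \eqref{eqn_basechange} gives
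\begin{equation}\label{eqn_free}
\Hom_{\widetilde{\cM}}(X_i\otimes T,X_j\otimes T')=\delta_{ij}\Hom_{\Ver}(T,T'),\qquad T,T'\in\Ver .
\end{equation}
Next, place an uncolored loop beside a strand colored by $Y$, and encircle the strand and the loop together by an uncolored circle. Sliding $Y$ over the loop and erasing shows that this tangle is the identity. In terms of partial traces,
\begin{equation}\label{eqn_fusion}
\id_Y=\sum_k d_k\,\ptr_{X_k}\big(P_{Y\otimes X_k}\big)=\sum_l d_l\,\ptr_{X_l^*}\big(P_{X_l^*\otimes Y}\big).
\end{equation}
The $l$th term of the last sum factors through $X_l\otimes T_l$, where $T_l$ is the transparent part of $X_l^*\otimes Y$. So every object of $\widetilde{\cM}$ has the form $\bigoplus X_i\otimes T_i$ with $T_i\in\Ver$, and $\widetilde{\cM}$ is a ribbon fusion category. Its transparent objects form $\Ver$, because an $X_i$ that is transparent in $\widetilde{\cM}$ is already so in $\cN$.

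\subsubsection*{Removal of $\Ver$}

Write $X_i\otimes X_j=\bigoplus_k X_k\otimes T_{ij}^k$. We claim that each $T_{ij}^k$ is a sum of invertible objects. There is nothing to prove for $p\leq3$, so let $p\geq5$. We adapt the averaging argument that proves Ocneanu rigidity \cite{eno}.

The action of $\mathfrak{sl}_2$ on tilting modules descends to a natural family $\xi_T:L_3\otimes T\to T$ on $\Ver$, which satisfies the Leibniz rule for tensor products. The Casimir element acts on $L_r$ by a nonzero multiple of $r^2-1$. Hence $\xi_{L_r}\neq0$ for $2\leq r\leq p-2$, and it suffices to show that $\xi$ vanishes on $T_{ij}^k$.

By \eqref{eqn_free}, the formula $\xi_{X_i\otimes T}:=\id\otimes\xi_T$ extends $\xi$ to a natural family on $\widetilde{\cM}$. We suppress the transparent leg $L_3$, and set
\[ J_{X,Y}:=\xi_{X\otimes Y}-\xi_X\otimes\id-\id\otimes\xi_Y . \]
This family is natural, and it is $\Ver$-linear in each variable: tensoring a variable by $T\in\Ver$ tensors $J$ by $\id_T$. So the family $f_X:=\sum_k d_k\ptr_{X_k}J_{X,X_k}$ is natural and $\Ver$-linear. It is determined by the morphisms $f_{X_i}:L_3\otimes X_i\to X_i$, and these vanish by \eqref{eqn_free}. Thus $f=0$.

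From the definition of $J$ we have
\[ J_{X_i,X_j}\otimes\id+J_{X_i\otimes X_j,X_k}=\id\otimes J_{X_j,X_k}+J_{X_i,X_j\otimes X_k}. \]
Take the partial trace over $X_k$, multiply by $d_k$ and sum. The two middle terms give values of $f$, so
\[ D^2J_{X_i,X_j}=\sum_k d_k\,\ptr_{X_k}J_{X_i,X_j\otimes X_k}. \]
Insert the second expression in \eqref{eqn_fusion} for the identity of $X_j\otimes X_k$. By naturality and linearity, $J$ moves onto the strand $X_l$. The sum over $k$ then removes the projection $P_{X_l^*\otimes X_j\otimes X_k}$, by the first expression in \eqref{eqn_fusion}. What remains is $f_{X_i}\otimes\id=0$. Therefore $\xi_{X_i\otimes X_j}=J_{X_i,X_j}=0$, and the claim is proved.

The objects $X_i$, together with $\Pi\otimes X_i$ when $p$ is odd, thus span a ribbon fusion subcategory $\cM$. Its transparent objects are transparent in $\widetilde{\cM}$, so they form $\Vect$ or $\sVect$. Its global dimension is $D^2$ or $2D^2$ respectively, and is nonzero. Finally, $\lambda=\sum(d_i/D)\varphi_i$ says that $F$ is the link invariant that defines $\tau_{\cM}$.
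\end{proof}

\subsection{The classification}

We can now state and prove our main theorem.

\begin{theorem}\label{thm_main}
Let $Z$ be an invariant of closed 3-manifolds with values in an algebraically closed field $\kk$ of characteristic $p>0$. The following are equivalent:
\begin{enumerate}
\item For some anomaly, $Z$ is a multiplicative invariant of moderate growth.
\item There are an integer $0\leq n\leq p-1$ and a category $\cM$ over $\kk$, modular up to parity, such that
\[ Z(M)=h(M)^n\,\tau_{\cM}(M)\quad\text{for all }M. \]
\end{enumerate}
Here $n=0$ if and only if $Z(S^2\times S^1)\neq0$. If $F$ is unchanged whenever $N$ is added to the framing of a component, then $\cM$ can be chosen so that the order of its twist divides the prime-to-$p$ part of $N$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop_converse} shows that (2) implies (1). Conversely, apply Theorem~\ref{thm_split} as long as $D=0$. Since $r_1$ decreases each time, we reach an invariant with $D\neq0$, to which Theorem~\ref{thm_fusion} applies. A positive exponent of $h$ can be brought into the range from $1$ to $p-1$ by Fermat's theorem. The criterion for $n=0$ holds because $h(S^2\times S^1)=0$ and $\tau_{\cM}(S^2\times S^1)\neq0$.

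The last hypothesis says that the $N$th power of the twist of $R$ is the identity. This persists when coupons are inserted, so it passes to $F_1$ and to the objects $X_i$. Their twists lie in $\kk^\times$, which has no $p$-torsion.
\end{proof}

\begin{corollary}\label{cor_tqft}
Let $\mathscr{V}$ be a TQFT over $\kk$, possibly with anomaly, such that $\dim\mathscr{V}(\Sigma_g)$ grows at most exponentially. Let $[M]\in\mathscr{V}(S^2)$ be the vector of $M$ with a ball removed. For every character $\chi$ of the algebra $\mathscr{V}(S^2)$, the invariant $\chi([M])$ has the form $h^n\tau_{\cM}$. If $\dim\mathscr{V}(S^2)=1$, then the normalized invariant of closed manifolds is $\tau_{\cM}$.
\end{corollary}

\begin{proof}
The invariant $\chi([M])$ is multiplicative, and its gluing matrix factors through $\mathscr{V}(\Sigma_g)$ as in Remark~\ref{rem_gluing}. In the last case, the TQFT takes the value $\dim\mathscr{V}(S^2)=1$ on $S^2\times S^1$, so $n=0$.
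\end{proof}

The invariants of theta functions are singled out as follows.

\begin{corollary}
Suppose that $Z$ has moderate growth and that $F(L)$ depends only on $\sL$. Then $Z$ is a power of $h$ times the Gauss sum invariant of a nondegenerate quadratic form on a finite abelian group of order prime to $p$.
\end{corollary}

\begin{proof}
The hypothesis passes to $F_1$, because $t$ is a linear combination of tangles. So we may assume that $D\neq0$. The two strands of $H$ are antiparallel parts of one component, and running them along an arc changes no linking numbers. Hence the canonical action on $H$ is trivial, and $H=H_0=K$. By Proposition~\ref{prop_reduced}, $\Phi(H)$ is the algebra of functions on a finite abelian group, whose order is $\dim H=D^2\neq0$ in $\kk$. Formula \eqref{eqn_gauss}, with $A=H$, is the required Gauss sum.
\end{proof}

\subsection{The congruences}

Let $\mathfrak{p}$ be a prime of $\overline{\mathbb{Q}}$ above $p$, with residue field $\kk=\overline{\mathbb{F}}_p$.

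\begin{theorem}\label{thm_congruence}
Let $\tau$ be the Reshetikhin--Turaev invariant of a modular category $\mathscr{B}$ over $\overline{\mathbb{Q}}$, normalized by $\tau(S^3)=1$, and suppose that its values are integral at $\mathfrak{p}$. Then there are an integer $0\leq n\leq p-1$ and a category $\cD$ over $\overline{\mathbb{Q}}$, modular up to parity and of global dimension prime to $\mathfrak{p}$, such that
\[ \tau(M)\equiv h(M)^n\,\tau_{\cD}(M)\pmod{\mathfrak{p}}\quad\text{for all }M. \]
We have $n>0$ if and only if $\mathfrak{p}$ divides the global dimension of $\mathscr{B}$. If this is so, and the twist of $\mathscr{B}$ has $p$-power order, then $\tau(M)\equiv h(M)^n$. In that case $\tau$ does not vanish on any $\mathbb{Z}/p$-homology sphere.
\end{theorem}

\begin{proof}
The anomaly of $\tau$ is a root of unity, and the rank of a matrix cannot increase under reduction. So the reduction of $\tau$ has moderate growth, and equals $h^n\tau_{\cM}$ by Theorem~\ref{thm_main}. A fusion category of nonzero global dimension lifts uniquely to the Witt vectors of $\kk$, and so do its braiding and twist \cite[\S9]{eno}, \cite{etingof}. Let $\cD$ be the generic fiber of the lift of $\cM$; it is defined over $\overline{\mathbb{Q}}$ by rigidity \cite{eno}. Transparent simple objects of $\cD$ reduce to transparent objects. For odd $p$, the lift of $\Pi$ is transparent with trivial twist, since its double braidings and its twist are roots of unity of $2$-power order that reduce to $1$. Thus $\cD$ is modular up to parity, and $\tau_{\cD}$ reduces to $\tau_{\cM}$.

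The criterion for $n>0$ holds because $\tau(S^2\times S^1)^2$ is the global dimension of $\mathscr{B}$. If the twist of $\mathscr{B}$ has $p$-power order, then $\cM$ has trivial twist by Theorem~\ref{thm_main}. All its objects are then transparent, and $\tau_{\cM}(M)=1$ whenever $h(M)\neq0$.
\end{proof}

\begin{remark}
Integrality is a hypothesis here, and we do not prove it. It is known for the $SU(2)$ and $SO(3)$ invariants at all roots of unity \cite{bcl}, and for the projective invariants of all simple Lie algebras at roots of unity of large prime order \cite{le}. The congruence also holds, with the same proof, for every Hennings or Lyubashenko invariant whose values are integral at $\mathfrak{p}$ and whose anomaly is a unit there.
\end{remark}

\begin{remark}
One may ask whether it would be enough in Theorem~\ref{thm_main} to assume that all the ranks $r_g$ are finite. Theta functions show that it would not. Fix a prime $\ell\neq p$ and $s\in\kk^\times$, and let
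\[ Z_s(M):=s^{\dim H_1(M,\mathbb{F}_\ell)}, \]
with anomaly $1$. For $s=\ell^r$ this is the Gauss sum invariant of the hyperbolic form on $\mathbb{F}_\ell^{2r}$. By the Mayer--Vietoris sequence, the gluing matrix of $Z_s$ is obtained, by repeating and rescaling rows and columns, from the matrix $\big(s^{\dim(W\cap W')}\big)$ indexed by the Lagrangian subspaces of $H_1(\Sigma_g,\mathbb{F}_\ell)$. So each $r_g$ is finite. If $s$ is transcendental over $\mathbb{F}_p$, then the diagonal gives the leading term of the determinant of this matrix, and
\[ r_g=\prod_{j=1}^g(\ell^j+1). \]
Such a $Z_s$ is not of the form $h^n\tau_{\cM}$, since by rigidity the values of $\tau_{\cM}$ are algebraic over $\mathbb{F}_p$. We do not know whether the state spaces of an actual TQFT in characteristic $p$ can grow faster than exponentially, that is, whether the growth hypothesis can be omitted from Corollary~\ref{cor_tqft}.
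\end{remark}

\end{document}
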